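\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\sa{\mathsf{a}}
\def\Pu{\mathcal{P}^+}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\title[Regularity of the singular strata]{On the $C^{2,\gamma}$ regularity of the singular strata in the nonlinear obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the obstacle problem with a convex operator of class $C^{1,\alpha}$, we prove that every stratum of the singular set is locally covered by a $C^{2,\gamma}$ manifold. No exceptional set is removed, and near an anomalous point the dimension of the manifold drops by one. An example shows that $\gamma$ cannot exceed $\alpha$.
\end{abstract}

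\maketitle

\section{Introduction}

This paper concerns the manifolds that cover the singular set in the nonlinear obstacle problem. Savin and Yu \cite{SY2} showed that they are of class $C^{1,1-}$ once a set of anomalous points is discarded. We show that they are of class $C^{2,\gamma}$, and that nothing has to be discarded.

The model is the \textit{classical obstacle problem} $\triangle u=\chi_{\{u>0\}}$, $u\ge0$, in a domain of $\R^d$. By the work of Caffarelli \cite{C1,C2}, a point $x$ on the free boundary $\partial\{u>0\}$ is either \textit{regular}, and the free boundary is smooth nearby, or \textit{singular}, and
$$u_{x,r}(\xi):=r^{-2}u(x+r\xi)\ \to\ p_x(\xi)=\tfrac12\,\xi\cdot A_x\xi\quad\mbox{as }r\to0.$$
The singular set $\Sigma$ is the union of the \textit{strata} $\Sigma^k=\{x\in\Sigma:\dim\ker A_x=k\}$, $0\le k\le d-1$, and $\Sigma^k$ is locally covered by a $C^1$ manifold of dimension $k$.

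Weiss \cite{W} improved this to a H\"older estimate for the tangent lines when $d=2$, and Colombo-Spolaor-Velichkov \cite{CSV} to $C^{1,\log^\eps}$ in all dimensions. Figalli-Serra \cite{FS} obtained $C^2$ curves in the plane. For $d\ge3$ they split $\Sigma^k$ into a \textit{good part} $\Sigma^k_g$, covered by $C^{1,1}$ manifolds, and a lower dimensional \textit{anomalous part} $\Sigma^k_a$. Higher regularity outside further exceptional sets is due to Figalli-Ros-Oton-Serra \cite{FRS} and Franceschini-Zato\'n \cite{FZ}. The frequency gap of Franceschini-Savin \cite{FrS} rules out anomalous points in the top stratum. In the lower strata they do occur, and there $u_{x,r}$ converges more slowly than any power of $r$.

We consider the \textit{nonlinear obstacle problem}
\begin{equation}\label{OP}
F(D^2u)=\chi_{\{u>0\}},\qquad u\ge0,
\end{equation}
with $F$ convex, uniformly elliptic and of class $C^{1,\alpha}$. Its regular points were studied by Lee \cite{L}. In \cite{SY1}, Savin and Yu proved that blow-ups at singular points are unique, and covered the lower strata by $C^{1,\log^\eps}$ manifolds. In \cite{SY2} they covered $\Sigma_g^k$ by $C^{1,1-}$ manifolds, and showed that $\dim\Sigma^k_a\le k-1$ for $k\le d-2$.

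Our main theorem treats the good and the anomalous points together.

\begin{thm}\label{T0}
Let $u$ solve \eqref{OP}. There is $\gamma>0$, depending only on $d$ and $\alpha$, such that each stratum $\Sigma^k$ is locally covered by a $k$-dimensional manifold of class $C^{2,\gamma}$.

Moreover, if $k\le d-2$, then

a) near any $x_0\in\Sigma^k$, the whole set $\Sigma$ lies in one such manifold;

b) near any $x_0\in\Sigma^k_a$, the whole set $\Sigma$ lies in a $C^{2,\gamma}$ manifold of dimension $k-1$.
\end{thm}

To our knowledge, this is new even for the Laplacian. On the good part, which contains the entire top stratum, the exponent can be identified.

\begin{thm}\label{T1}
a) The set $\Sigma^k_g$ is locally covered by a $k$-dimensional $C^{2,\gamma}$ manifold for every $\gamma<\alpha$, with the extra restriction $\gamma<\frac12$ when $k=d-2$.

b) For all $\alpha\in(0,1)$ and $1\le k\le d-1$, there are an operator $F$ and a solution for which $\Sigma=\Sigma_g^k$ is a $k$-dimensional manifold that is not $C^{2,\gamma}$ for any $\gamma>\alpha$.
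\end{thm}

The exponent produced by the proof of Theorem \ref{T0} is small. We do not know whether every $\gamma<\alpha$ is admissible across the anomalous points.

The proof of Theorem \ref{T0} does not use a rate of convergence to the blow-up. Since $u(x-\xi)$ solves \eqref{OP} as a function of $\xi$, the odd part of $u$ about a singular point satisfies a linear equation. It decays almost cubically, even at anomalous points. This allows us to compare the mollifications of $\nabla u$ at different scales. On $\Sigma$ they agree up to a matrix factor, a constant, and an error which is small in $C^{2,\gamma}$. Summing the errors gives a $C^{2,\gamma}$ map that vanishes on $\Sigma$.

Related results are known for other problems. For the Alt-Phillips problem, Choi-Kim-Lee \cite{CKL} cover the top stratum by a $C^{2,\delta}$ hypersurface. They also use a power decay of tangential derivatives to cover the other strata by countably many manifolds with H\"older continuous tangent planes. For mean curvature flow, Sun-Wang-Xue \cite{SWX} cover the cylindrical singular set by $C^{2,\delta}$ manifolds outside a lower dimensional part.

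In Section 2 we collect known results. Section 3 deals with the odd part of the solution, and Section 4 with the comparison of scales. Theorem \ref{T0} for $k\le d-2$ is proved in Section 5. In Section 6 we prove Theorem \ref{T1}, which contains the case $k=d-1$.

\section{Some known results}

\subsection{The operator}
We assume that $F(0)=0$, that $F$ is convex and uniformly elliptic with constant $\Lambda$, and that $[DF]_{C^\alpha}\le C_F$ for some $\alpha\in(0,1)$. \textit{Universal} constants depend only on $d,\Lambda,\alpha,C_F$. A \textit{solution} always means a solution to \eqref{OP}. We write $a:M=\sum a_{ij}M_{ij}$, $L_U=DF(D^2U):D^2$, and
$$\|f\|_\lambda=\Big(\frac1{|B_\lambda|}\int_{B_\lambda}f^2\Big)^{1/2}.$$

Near the free boundary, a solution $U$ satisfies $|D^2U|\le C$ with $C$ universal \cite{L}. Hence $|\nabla U|\le C\sqrt U$. In $\{U>0\}$ we have $L_U\partial_eU=0$ and, by convexity, $L_UU\ge1$.

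Suppose $V,V'$ have bounded Hessians and solve $F(D^2V)=F(D^2V')=1$ in a ball of radius $\varrho$. By the Evans-Krylov and Schauder estimates \cite{CC}, in the concentric ball of radius $\varrho/2$ we have $|D^3V|\le C/\varrho$ and
\begin{equation}\label{sch}
\varrho|\nabla w|+\varrho^2|D^2w|\le C\sup|w|\qquad\mbox{for $w=V-V'$ or $w=\partial_eV$.}
\end{equation}

Let $\Pu$ be the maximal Pucci operator. If $w$ is a directional derivative of a solution, or the difference of two solutions, then $\Pu(D^2w^\pm)\ge0$ in the whole domain, in the viscosity sense. We often use the local maximum principle \cite[Theorem 4.8]{CC}:
\begin{equation}\label{lmp}
\Pu(D^2z)\ge-E\ \mbox{ in }B_\lambda\quad\Longrightarrow\quad \sup_{B_{\lambda/2}}z\le C_0\|z^+\|_\lambda+CE\lambda^2.
\end{equation}

\subsection{The singular set}
Following \cite{SY2}, a point $x\in\Sigma^k$ with $k\le d-2$ is \textit{anomalous} if for every $\beta>0$ we have $\sup_{B_1}|u_{x,r}-p_x|\ge r^\beta$ for all small $r$. For $k=d-1$ this is required for some $\beta<1$. All other singular points are \textit{good}.

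\begin{thm}[\cite{SY1,SY2,FrS}]\label{known}
Let $x_0\in\Sigma^k$.

a) If $k\le d-2$ and $\eta>0$, then there is $r>0$ such that
$$|u(x+\xi)-p_{x_0}(\xi)|\le\eta|\xi|^2\quad\mbox{for }x\in\Sigma\cap B_r(x_0),\ |\xi|\le r.$$

b) If $x_0\in\Sigma^k_g$ and $\beta<1$, then there are $r,C>0$ such that
$$|u(x+\xi)-p_x(\xi)|\le C|\xi|^{2+\beta}\quad\mbox{for }x\in\Sigma^k_g\cap B_r(x_0),\ |\xi|\le r.$$

c) $\Sigma_a^{d-1}=\emptyset$. For $k=d-1$, in b) we also have $|\nabla u(x+\xi)-A_x\xi|\le C|\xi|^{1+\beta}$.
\end{thm}

Parts a) and b) are Theorems 3.1 and 5.1 of \cite{SY2}, applied after a dilation (Lemma 5.3 there supplies the required lower bound on $D^2u$). The gradient bound is \cite[Lemma 5.4]{SY2}. Anomalous points in $\Sigma^{d-1}$ come only from Step 5 in the proof of \cite[Lemma 5.1]{SY2}. That step requires a homogeneous solution to the thin obstacle problem with frequency in $(2,3)$, and none exists by \cite[Theorem 1]{FrS}.

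Points of $\Sigma^0$ are isolated in $\Sigma$ and good \cite{SY2}, so from now on $k\ge1$.

\section{The odd part of the solution}\label{odd}

In Sections 3--5 we assume $0\in\Sigma^k$ with $1\le k\le d-2$. We write $p=p_0$, $A=A_0$, $m=d-k\ge2$, and denote by $y$ the component of $\xi$ orthogonal to $\ker A$. After a linear change of variables, $DF(A)=I$. After a dilation, $u$ is defined in $B_4$ and
\begin{equation}\label{close}
|u(x+\xi)-p(\xi)|\le\eta|\xi|^2\quad\mbox{for }x\in\Sigma\cap B_1,\ |\xi|\le2.
\end{equation}
We fix the exponents
$$\theta_i=\frac12\Big(\frac\alpha{200}\Big)^i,\quad\theta=\theta_k,\quad\kappa=\frac{\alpha\theta}{40d},\quad\eps=\frac\kappa{100d},\quad\gamma=\frac{\eps\theta}5,\quad\sigma=\frac\gamma2.$$

The small parameters $\eta_0,\eta_1,\tau,\eta,\rho,r_0$ are chosen in this order. Constants $C,c$ may depend on $F$, $p$ and the first four parameters, but never on a parameter that they multiply or on a later one. Only constants written $C_\rho$ depend on $\rho$. We always take $r\le r_0$, so positive powers of $r$ absorb all these constants.

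If $U$ is a solution with $|U-p|\le C\eta\lambda^2$ in $B_{2\lambda}$, then by \eqref{sch}
\begin{equation}\label{tube}
U\ge c\tau^2\lambda^2,\quad|D^2U-A|\le C\eta\tau^{-2}\qquad\mbox{in }B_\lambda\cap\{|y|>\tau\lambda/2\}.
\end{equation}
In particular $|DF(D^2U)-I|\le\tau$ there. The remaining tube has small capacity, and this gives a harmonic approximation.

\begin{lem}\label{harm}
Given $\eta_1>0$, the following holds for $\tau$ small. Let $f\in C(\overline B_\lambda)$. Suppose that in $B_\lambda\cap\{|y|>\tau\lambda\}$ we have $f\in C^2$ and $|a:D^2f|\le E\lambda^{-2}$, with $|a(\xi)-I|\le\tau$. Suppose also that
$$\big\|(|f|-C_0\|f\|_\lambda)^+\big\|_{\lambda/2}\le E.$$
Then $\|f-h\|_{\lambda/4}\le\eta_1\|f\|_\lambda+CE$ for some $h$ harmonic in $B_{\lambda/2}$.
\end{lem}

\begin{proof}
Normalize $\lambda=\|f\|_1=1$. If $E\ge\tau$, take $h=0$. Otherwise consider a sequence of such functions with $E\le\tau\to0$. By \eqref{lmp} and the Krylov-Safonov estimate, a subsequence converges locally uniformly in $B_1\setminus\{y=0\}$ to a harmonic function. By the last hypothesis, the limit is bounded by $C_0$ in $B_{1/2}$, and the convergence holds in $L^2(B_{1/2})$. Since $m\ge2$, the set $\{y=0\}$ is removable.
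\end{proof}

Fix a radial $\varphi\in C_c^\infty(B_{1/4})$ with integral one, and let $\varphi_\lambda=\lambda^{-d}\varphi(\cdot/\lambda)$. The next lemma is a version of Simon's three annulus lemma \cite{Si}. It uses that odd harmonic functions have no terms of degree $0$ or $2$.

\begin{lem}\label{three}
Given $\eta_0>0$, the following holds for $\eta_1$ small. Let $\frac12\le\beta\le2-\sigma$ and $0\le s<R$. Suppose that $\|f\|_R\le ER^{1+\beta}$, and that for each positive $\lambda\in[s,R]$ there is an odd harmonic function $h$ with
$$\|f-h\|_{\lambda/4}\le\eta_1\|f\|_\lambda+E\lambda^{1+\beta}.$$
Let $b_\lambda=\nabla(f*\varphi_\lambda)(0)$. Then for $s\le\lambda'\le\lambda\le R$,
\begin{gather*}
\|f-b_\lambda\cdot\xi\|_\lambda\le\eta_0\lambda|b_\lambda|+CE\lambda^{1+\beta},\\
|b_\lambda|\le2(\lambda/\lambda')^\sigma|b_{\lambda'}|+CE\lambda^\beta,\qquad|b_{\lambda'}|\le2(\lambda/\lambda')^\sigma(|b_\lambda|+CE\lambda^\beta).
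\end{gather*}
\end{lem}

\begin{proof}
Let $D_\lambda=\lambda^{-1}\|f-b_\lambda\cdot\xi\|_\lambda$. Then
$$\delta:=\lambda^{-1}\|f-h\|_{\lambda/4}\le\eta_1(|b_\lambda|+D_\lambda)+E\lambda^\beta.$$
Let $\vartheta$ be small and $\lambda'\in[\vartheta\lambda,\lambda]$. The mean value property gives $|b_{\lambda'}-\nabla h(0)|\le C_\vartheta\delta$. Since $h-\nabla h(0)\cdot\xi$ vanishes to third order, $D_{\vartheta\lambda}\le C\vartheta^2D_\lambda+C_\vartheta\delta$. Fix $\vartheta$ with $C\vartheta^2\le\vartheta^{2-\sigma}/8$. Given a small $\eta_2$, for $\eta_1$ small enough we find
$$D_{\vartheta\lambda}\le\tfrac14\vartheta^\beta D_\lambda+\eta_2|b_\lambda|+CE\lambda^\beta,\qquad|b_{\lambda'}-b_\lambda|\le\eta_2(|b_\lambda|+D_\lambda)+CE\lambda^\beta.$$

We claim that $D_\lambda\le4\eta_2|b_\lambda|+KE\lambda^\beta$ for a large constant $K$. This is clear for $\lambda\ge\vartheta R$. If it holds at $\lambda$, then
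\begin{equation}\label{bstep}
|b_{\lambda'}-b_\lambda|\le2\eta_2|b_\lambda|+(\eta_2K+C)E\lambda^\beta.
\end{equation}
Hence $|b_\lambda|\le2|b_{\vartheta\lambda}|+2(\eta_2K+C)E\lambda^\beta$, and
$$D_{\vartheta\lambda}\le4\eta_2|b_{\vartheta\lambda}|+\big(\tfrac14\vartheta^\beta K+4\eta_2^2K+C\big)E\lambda^\beta.$$
This is the claim at $\vartheta\lambda$. The first conclusion follows if $4\eta_2\le\eta_0$. The other two follow by iterating \eqref{bstep}, with $\eta_2$ so small that $(1-2\eta_2)^{-1}\le\min\{2,\vartheta^{-\sigma}\}$.
\end{proof}

For $x\in\Sigma\cap B_{1/2}$ and $r\le r_0$ we use the notation
$$U=u_{x,r},\qquad\omega=r^{1-\sigma},\qquad H_\lambda=D^2(U*\varphi_\lambda)(0),\qquad H=H_{x,r}=H_1.$$

\begin{lem}\label{basic}
Let $|e|=1$ and $0<\lambda'\le\lambda\le r^{-1/2}$. Then

a) $|U(\xi)-U(-\xi)|\le C\omega\lambda^{3-\sigma}$ in $B_\lambda$;

b) $\|\partial_eU-H_\lambda e\cdot\xi\|_\lambda\le\eta_0\lambda|H_\lambda e|+C\omega\lambda^{2-\sigma}$;

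c) $|H_\lambda e|\le2(\lambda/\lambda')^\sigma(|H_{\lambda'}e|+C\omega\lambda^{1-\sigma})$, and the same holds with $H_\lambda$ and $H_{\lambda'}$ exchanged;

d) $|\partial_eU|\le C\lambda^2(|He|+\omega)$ in $B_\lambda$, if $\lambda\ge1$;

e) $|H\xi|\le C\omega$, if $|\xi|\le1$ and $x+r\xi\in\Sigma$.
\end{lem}

\begin{proof}
We first work without rescaling. The function $v=u(x+\xi)-u(x-\xi)$ is odd and is a difference of two solutions. By \eqref{close}, \eqref{tube} and \eqref{lmp}, Lemma \ref{harm} applies to $v$ with $E=0$ at all scales $\lambda\le1$, and we may replace $h$ by its odd part. So Lemma \ref{three} applies with $\beta=2-\sigma$. Since $|v|\le C|\xi|^2$, we have $|b_{\lambda'}|\le C\lambda'$. Letting $\lambda'\to0$ gives $|b_\lambda|\le C\lambda^{2-\sigma}$. By \eqref{lmp}, $|v|\le C|\xi|^{3-\sigma}$, which is a).

Lemma \ref{harm} also applies to $w=\partial_eu(x+\cdot)$, whose even part is $\frac12\partial_ev$. In $B_{\lambda/4}$, this even part is bounded by $C\lambda^{2-\sigma}$ outside the tube $\{|y|\le\tau\lambda\}$, by \eqref{sch}. Inside the tube it is bounded by $C_0\|w\|_\lambda$. Hence
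$$\|\partial_ev\|_{\lambda/4}\le C\tau\|w\|_\lambda+C\lambda^{2-\sigma}.$$
For $\tau$ small, $w$ therefore satisfies the hypotheses of Lemma \ref{three} with $\beta=1-\sigma$. After rescaling we obtain b) and c). Together with \eqref{lmp} they give d).

For e), the kernel $\nabla\varphi_2$ is odd, so a) gives $|\nabla(U*\varphi_2)|\le C\omega$ at both $0$ and $\xi$. The difference of these two values is
$$\int_0^1\nabla(\partial_\xi U*\varphi_2)(t\xi)\,dt.$$
By b), this equals $H_2\xi$ up to an error $C\eta_0|H_2\xi|+C\omega$. Thus $|H_2\xi|\le C\omega$, and we conclude by c).
\end{proof}

Let $\mu_1\le\dots\le\mu_d$ be the absolute values of the eigenvalues of $H$, with orthonormal eigenvectors $e_1,\dots,e_d$. Since $|H-A|\le C\eta$, we have $\mu_k\le C\eta\le1$ and $\mu_{k+1}\ge c$. The quantity
$$\mu=\mu(x,r):=\mu_k$$
measures how far $U$ is from being invariant in $k$ directions.

If $x'\in\Sigma\cap B_r(x)$, then d) and c) at $x'$ give $|H_{x,r}e|\le C\rho^{-\sigma}(|H_{x',\rho r}e|+\omega)$. By the min-max principle,
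\begin{equation}\label{persist}
\mu(x,r)\ge r^{1-\gamma}\quad\Longrightarrow\quad\mu(x',\rho r)\ge c\rho^\sigma\mu(x,r).
\end{equation}

We also need an elementary fact.

\begin{lem}\label{sep}
Let $\mathcal F$ be a symmetric convex subset of a vector space. Let $l$ and $b$ be linear maps into $\R$ and $\R^d$ with $|l|\le K|b|+E$ on $\mathcal F$. Then $|l-M\cdot b|\le E$ on $\mathcal F$, for some $M\in\R^d$ with $|M|\le K$.
\end{lem}

\begin{proof}
We have $\sup_{f\in\mathcal F}\min_{|M|\le K}(l(f)-M\cdot b(f))\le E$. Apply the minimax theorem and use the symmetry of $\mathcal F$.
\end{proof}

\section{Comparison of different scales}\label{scales}

A \textit{kernel} is an odd function $\psi\in C_c^\infty(B_1)$, possibly vector valued. We write $\|\psi\|_*=\|\psi\|_{W^{6,1}}$ and $\psi^s=s^{-d-1}\psi(\cdot/s)$. The basic example is $\phi_0=\nabla\varphi$, for which $U*\phi_0^s=\nabla(U*\varphi_s)$.

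We also need a kernel adapted to a matrix $H$ close to $A$. Let $\Pi$ be the orthogonal projection onto the eigenvectors of the $m$ largest eigenvalues of $H$. Set
$$\sa=DF(H),\qquad\varphi^\sa=(\det\sa)^{-1/2}\varphi(\sa^{-1/2}\,\cdot),\qquad\phi_H=\Pi\,\sa\nabla\varphi^\sa.$$
Then $\|\phi_H-\phi_{H'}\|_*\le C|H-H'|^\alpha$, and for $H=H_{x,r}$,
\begin{equation}\label{rank}
D(U*\phi_H)(0)=A+O(\eta^\alpha).
\end{equation}
Let $s'\le s\le1$. By Newton's theorem, $\varphi^\sa_s-\varphi^\sa_{s'}=\sa:D^2\Gamma_0$, where $\Gamma_0\in C_c^\infty(B_1)$ is a function of $\xi\cdot\sa^{-1}\xi$. Thus $\Gamma=\Pi\sa\nabla\Gamma_0$ is parallel to $\Pi\xi$, and
\begin{equation}\label{newton}
\phi_H^s-\phi_H^{s'}=\sa:D^2\Gamma,\qquad\Gamma=0\mbox{ on }\ker\Pi,\qquad\|\Gamma\|_{C^2}\le C(s')^{-d-1}.
\end{equation}

Put $\mu_0=0$, and let $n$ be the largest index in $\{0,\dots,k\}$ with $\mu_n\le r^{\theta_n}$. Let
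$$W=\mathrm{span}\{e_1,\dots,e_n\},$$
and denote by $\xi'$ the component of $\xi$ in $W^\perp$. Note that $n=k$ exactly when $\mu\le r^\theta$. In all cases $\mu_{n+1}\ge r^{1/2}$.

\begin{defi}
A kernel $\psi$ is \textit{negligible} at $(x,r)$ if $\|\psi\|_*\le r^{-9\eps}$ and
$$|(\partial_eU*\psi)(t)|\le r^\kappa(|He|+\omega)\qquad\mbox{for all }|e|=1,\ t\in W\cap B_2.$$
\end{defi}

The main lemma of this section is the following dichotomy.

\begin{lem}\label{main}
Let $r^\eps\le s'\le s\le1$.
\begin{enumerate}
\item If $\mu\le r^\theta$, then $\phi_H^s-\phi_H^{s'}$ is negligible. Moreover, $|U-q|\le Cr^{\theta/(4d)}$ in $B_{10}$ for some quadratic polynomial $q$.
\item If $\mu>r^\theta$ and $\phi\in\{\phi_0,\phi_H\}$, then $\phi^s-M\phi_0^{s'}$ is negligible for some matrix $M$ with $|M|\le C(s/s')^\sigma$.
\end{enumerate}
\end{lem}

In case (1) the contact set is very thin, and it barely affects the transversal part of the gradient. In case (2) its effect need not be small like a power of $r$. However, the effect is almost the same at all points of $W$, and it is recorded by $M$. The bound on $\|\cdot\|_*$ is immediate in both cases, since $\|\phi^{s'}\|_*\le Cr^{-7\eps}$.

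\begin{proof}[Proof of (1)]
Let $\delta=r^\theta$, $\zeta=\delta^{1/(4d)}$ and $R=1/\zeta$. Here $W=\ker\Pi$ makes an angle at most $C\eta$ with $\ker A$. So $U\ge c|\xi'|^2$ on $W^\perp$ by \eqref{close}, and Lemma \ref{basic} d) gives
$$U\ge c|\xi'|^2-C\delta R^3\quad\mbox{in }B_R.$$
Since $m\ge2$, the contact set has measure at most $C\delta R^{k+3}$ in $B_R$. Let $h$ solve $F(D^2h)=1$ in $B_R$ with $h=U$ on $\partial B_R$. The ABP estimate gives $|U-h|\le CR^3\delta^{1/d}=C\zeta$. Also $|D^3h|\le C/R$ near the origin. Hence the second order Taylor polynomial $q$ of $h$ satisfies $|U-q|\le C\zeta$ in $B_{10}$. In particular $|H-D^2q|\le C\zeta$.

Let $\ell=\zeta^{\alpha/5}=r^{2\kappa}$ and $w=\partial_eU/(|He|+\omega)$, so that $|w|\le C$ in $B_{10}$. In $B_9\cap\{|\xi'|\ge\ell\}$, \eqref{sch} gives $|D^2U-H|\le C\zeta\ell^{-2}$ and $|D^2w|\le C\ell^{-2}$. Since $L_Uw=0$,
$$|\sa:D^2w|\le C\zeta^\alpha\ell^{-4}=C\ell\quad\mbox{in this set.}$$

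With a cutoff in $\xi'$, split the function in \eqref{newton} as $\Gamma=\Gamma_1+\Gamma_2$, where $\Gamma_1$ is supported in $\{|\xi'|\le2\ell\}$ and $\Gamma_2$ in $\{|\xi'|\ge\ell\}$. Since $\Gamma=0$ on $W$, we have $|D^2\Gamma_1|\le C\ell^{-1}\|\Gamma\|_{C^2}$, on a set of measure at most $C\ell^2$. Integrating by parts in the term with $\Gamma_2$, we get for $t\in W\cap B_2$
\[
|w*(\sa:D^2\Gamma)(t)|\le C\ell\|\Gamma\|_{C^2}\le Cr^{2\kappa-(d+1)\eps}\le r^\kappa.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (2)]
Now $n\le k-1$, so $\dim W^\perp\ge3$. Set
$$\zeta=r^{\theta_{n+1}},\qquad\delta=r^{\theta_n}=\zeta^{200/\alpha},\qquad R=\zeta^{-1},\qquad\ell=\zeta^{15},\qquad\varrho=\zeta^{27}.$$
By the choice of $n$, we have $\mu_n,\omega\le\delta$ and $\mu_{n+1}\ge\zeta$.

Let $\mathcal U$ be the family of solutions $\tilde U(\xi)=U(t\pm\xi)$ with $t\in W$, $|t|\le10R$. By Lemma \ref{basic} a), d) and the $C^{1,1}$ bound,
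\begin{equation}\label{near}
|\tilde U-U|\le C\delta R^3\le\delta^{2/3},\qquad|\nabla\tilde U-\nabla U|\le C\delta^{1/3}\qquad\mbox{in }B_{20R}.
\end{equation}
Let $\mathcal F$ be the convex hull of the odd functions
$$f_{e,t}(\xi)=\frac{\partial_eU(t+\xi)-\partial_eU(t-\xi)}{2(|He|+\omega)},\qquad|e|=1,\quad t\in W\cap B_2.$$
This set is symmetric. Each $f\in\mathcal F$ is a convex combination of functions $w$, where $w$ is a multiple of a directional derivative of some $\tilde U=U(t\pm\cdot)$ with $|t|\le2$, and
$$|w|\le C_1R^2\quad\mbox{in }B_{10R}.$$

In Steps 1 and 2 we show that all $f\in\mathcal F$ almost solve the same linear problem, except near $W$. In Step 3 we show that a neighborhood of $W$ has little influence. In Step 4 we apply Lemma \ref{three}.

\smallskip
\textit{Step 1: $|L_Uf|\le\zeta^7$ in $B_{2R}\cap\{U\ge\varrho^2\}$.}

Both $U$ and $\tilde U$ are positive in a ball of radius $c\varrho$ around any point of this set. By \eqref{sch} and \eqref{near},
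$$|L_Uw|=|(L_U-L_{\tilde U})w|\le C(\delta^{2/3}\varrho^{-2})^\alpha\varrho^{-2}R^2\le\zeta^7.$$

\smallskip
\textit{Step 2: $|f|\le\zeta^7$ in $B_{2R}\cap\{U\le\varrho^2\}\cap\{|\xi'|\ge\ell\}$.}

Write a point of this set as $\bar\xi=\bar t+\lambda\nu$, with $\bar t\in W$, $\nu\in W^\perp$, $|\nu|=1$ and $\ell\le\lambda\le2R$. We look for a derivative of $\tilde U$ that dominates $w$ at $\bar\xi$.

By Lemma \ref{basic} c),
$$|H_{2\lambda}e|\le C\delta R|e|\ \mbox{ on }W,\qquad|H_{2\lambda}e|\ge\zeta^2|e|\ \mbox{ on }W^\perp.$$
As $H_{2\lambda}$ is symmetric, the $W$ component of $H_{2\lambda}e$ is at most $C\delta R|e|$ for every $e$. So there is $e\in W^\perp$ with $|e|\le2\zeta^{-2}$ and $|H_{2\lambda}e-\nu|\le C\delta R^3$. Let $\hat U=\tilde U(\bar t+\cdot)\in\mathcal U$. Lemma \ref{basic} b) and \eqref{near} give
$$\lambda^{-1}\|\partial_e\hat U-\nu\cdot\xi\|_{2\lambda}\le3\eta_0.$$
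For either sign, the function
$$g=\lambda^{-1}\partial_e\hat U\pm\frac{w(\bar t+\cdot)}{4C_1R^2}$$
is a multiple of a directional derivative of $\hat U$. We show that $g(\lambda\nu)\ge0$, by the argument of Caffarelli \cite{C2}.

Rescale to $\lambda=1$. Then $\hat U$ is universally bounded in $B_2$, and $(\frac14-g)^+$ has $L^2$ norm at most $C\eta_0$ in $B_{1/2}(\nu)$. Choose universal $c_1,c_2>0$ with $c_1\hat U\le\frac18$ and $c_2L_{\hat U}|\xi-\nu|^2\le c_1$. Let $B=B_{1/4}(\nu)$. By \eqref{lmp} for $g^-$, we have $g\ge-C\eta_0$ in $\overline B$. A point of $\overline B$ where $\hat U\ge c_2/(32c_1)$ has a universal neighborhood in $\{\hat U>0\}$. There \eqref{lmp} applies to $\frac14-g$, and gives $g\ge\frac14-C\eta_0$ at that point. So for $\eta_0$ small and universal,
$$g-c_1\hat U+c_2|\xi-\nu|^2\ge0\quad\mbox{on }\partial(B\cap\{\hat U>0\}).$$
The left side is a supersolution for $L_{\hat U}$. Hence $g(\nu)\ge0$ if $\hat U(\nu)>0$, while $g(\nu)=0$ otherwise.

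Using both signs, and $|\nabla\tilde U|\le C\sqrt{\tilde U}$, we find
$$|w(\bar\xi)|\le4C_1R^2\ell^{-1}|e|\,|\nabla\tilde U(\bar\xi)|\le C\zeta^{-19}\varrho\le\zeta^7.$$

\smallskip
\textit{Step 3: A barrier near $W$.}

Let $a=\vartheta\,DF(D^2U)+(1-\vartheta)I$, where $\vartheta$ is a smooth cutoff in $U$ which equals $1$ for $U\ge\varrho^2$ and $0$ for $U\le\varrho^2/2$. These coefficients are H\"older continuous. Let $\Psi_0=(\ell/|\xi'|)^{1/2}$, and solve
$$a:D^2\Psi=0\ \mbox{ in }D=B_{4R}\cap\{|\xi'|>\ell\},\qquad\Psi=\Psi_0\ \mbox{ on }\partial D.$$
We claim that $0\le\Psi\le2\Psi_0$.

Suppose instead that $K=\max\Psi/\Psi_0>2$. Let the maximum be attained at $\bar\xi=\bar t+\bar\xi'$, and put $\lambda=|\bar\xi'|$ and $B=B_{\lambda/2}(\bar\xi)$. The function $g=(\Psi/K-\Psi_0)/\Psi_0(\bar\xi)$ is nonpositive, vanishes at $\bar\xi$, and is at most $-c$ on $B\cap\partial D$. Since $\dim W^\perp\ge3$, we have $\triangle\Psi_0\le-\frac14|\xi'|^{-2}\Psi_0$. Therefore
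$$\lambda^2a:D^2g\ge c-C|a-I|\quad\mbox{in }B\cap D.$$
By \eqref{close} and \eqref{near}, $|U(\bar t+\cdot)-p|\le C\eta\lambda^2$ in $B_{4\lambda}$. So by \eqref{tube}, $|a-I|\le\tau$ in $B$ outside a set of measure $C\tau^2|B|$. Apply the ABP estimate in $B\cap D$ to $g-c'\lambda^{-2}|\xi-\bar\xi|^2$, with $c'$ small. It gives $g(\bar\xi)\le-c'/4+C\tau^{2/d}$, a contradiction for $\tau$ small.

We extend $\Psi$ by $1$ to $\{|\xi'|\le\ell\}$.

\smallskip
\textit{Step 4: Conclusion.}

For $f\in\mathcal F$, let $z=(|f|-\zeta^7-C_1R^2\Psi)^+$. At a point of $B_{2R}$ where $z>0$, we have $|\xi'|>\ell$, and then $U>\varrho^2$ by Step 2. Hence $\Pu(D^2z)\ge-\zeta^7$ in $B_{2R}$, by Step 1. For $\zeta\le\lambda\le R$, \eqref{lmp} gives
$$|f|\le C_0\|f\|_\lambda+C\zeta^5+2C_1R^2\Psi_0\quad\mbox{in }B_{\lambda/2}.$$
Also $R^2\|\Psi_0\|_{\lambda/2}\le CR^2(\ell/\lambda)^{1/2}\le C\zeta^5$. With Step 1 and \eqref{tube}, we see that Lemma \ref{harm} applies at these scales with $E=C\zeta^5$.

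Recall that $f$ is odd and $\|f\|_R\le C_1R^2$. So Lemma \ref{three} applies on $[\zeta,R]$ with $\beta=2-\sigma$ and $E=C\zeta^{1-\sigma}$. Since $s'\ge r^\eps\ge\zeta$, it yields
$$|f*\phi^s(0)|\le Cs^{-1}\|f\|_s\le C(s/s')^\sigma|f*\phi_0^{s'}(0)|+C\zeta^{1/2}.$$
By Lemma \ref{sep}, applied to each component, there is a matrix $M$ with $|M|\le C(s/s')^\sigma$ such that $\psi=\phi^s-M\phi_0^{s'}$ satisfies $|f*\psi(0)|\le C\zeta^{1/2}\le r^\kappa$ on $\mathcal F$. Finally, $\psi$ is odd, so $f_{e,t}*\psi(0)=(\partial_eU*\psi)(t)/(|He|+\omega)$.
\end{proof}

\section{The lower strata}\label{lower}

Fix a finite set $S\subset\Sigma\cap B_{r_0}$. No constant below depends on $S$. For $x\in S$ let $S_{x,r}=\{\xi\in B_1:x+r\xi\in S\}$, and define the seminorms
\begin{gather*}
[g]_{x,r}=r^{-1-\gamma}\inf\{\|\Psi\|_{C^{2,\gamma}(\R^d)}:\Psi=g\mbox{ on }S_{x,r}\},\\
N_{x,r}(\psi)=[\,U*\psi-U*\psi(0)\,]_{x,r}.
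\end{gather*}
We omit the subscripts when they are $x,r$. Note that
$$[g_1g_2]\le Cr^{1+\gamma}[g_1][g_2],\qquad[g_1g_2]\le C\|g_1\|_{C^3(B_2)}[g_2].$$

\begin{prop}\label{ind}
For all $x\in S$ and $r\le r_0$,
\begin{enumerate}
\item $N(\phi_H)\le r^\gamma$;
\item if $\mu>r^\theta$, then $N(\phi_0)\le r^\gamma$;
\item if $\mu\ge r^{1-\gamma}$, then $N(\phi_0)\le\mu^{-\eps}r^\gamma$.
\end{enumerate}
\end{prop}

Part (3) is auxiliary. We first show how the other two parts imply the main result.

\begin{proof}[Proof of Theorem \ref{T0} for $k\le d-2$]
Take $x=0$ and $r\le r_0$, and let $\phi=\phi_H$. Apply (1) to finite sets that increase to a dense subset of $\Sigma\cap B_r$. By the Arzel\`a-Ascoli theorem there is $\Psi$ with $\|\Psi\|_{C^{2,\gamma}}\le Cr^{1+2\gamma}$ such that
$$\Phi=U*\phi-U*\phi(0)-\Psi$$
vanishes on $B_1\cap r^{-1}\Sigma$. By \eqref{rank}, $D\Phi(0)$ has rank at least $m$. Choose $m$ components of $\Phi$ with independent differentials. Near $0$, their common zero set is a $C^{2,\gamma}$ manifold of dimension $k$. This proves a).

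Now let $0$ be anomalous. If $\mu(0,r)\le r^\theta$ for all small $r$, then Lemma \ref{main} (1) shows that $u$ is pointwise $C^{2,\theta/(4d)}$ at $0$, which is impossible. So we can choose $r\le r_0$ with $\mu>r^\theta$, and repeat the argument with (2) and $\phi=\phi_0$. Then $D\Phi(0)=H+O(r^{1+2\gamma})$ has rank at least $m+1$. This proves b).
\end{proof}

Proposition \ref{ind} is proved by induction, from small radii to large ones. We need two lemmas. Below, $\max_{x'}$ is taken over $x'\in S\cap B_r(x)$.

\begin{lem}\label{glue}
For every kernel $\phi$,
$$N_{x,r}(\phi^\rho)\le C\max_{x'}N_{x',\rho r}(\phi)+C_\rho r^{-1-\gamma}\max_{S_{x,r}}|U*\phi^\rho-U*\phi^\rho(0)|.$$
\end{lem}

\begin{proof}
Let $\{\xi^j\}$ be a maximal $\rho/4$-separated subset of $S_{x,r}$, and $x^j=x+r\xi^j$. Take cutoffs $\vartheta_j$ supported in $B_{\rho/2}(\xi^j)$, with $|D^i\vartheta_j|\le C\rho^{-i}$ and $\sum\vartheta_j=1$ on $S_{x,r}$. We have
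$$U*\phi^\rho(\xi^j+\rho\xi)=\rho\,u_{x^j,\rho r}*\phi(\xi).$$
Let $\Psi_j$ be admissible in the definition of $N_{x^j,\rho r}(\phi)$. Then
$$\sum_j\vartheta_j\Big(\rho\Psi_j\Big(\frac{\xi-\xi^j}\rho\Big)+U*\phi^\rho(\xi^j)-U*\phi^\rho(0)\Big)$$
is admissible for $N_{x,r}(\phi^\rho)$. The supports have bounded overlap, so the terms with $\Psi_j$ have total $C^{2,\gamma}$ norm at most $C\rho^{-1-\gamma}\max\|\Psi_j\|_{C^{2,\gamma}}$. The estimate follows.
\end{proof}

\begin{lem}\label{err}
a) For every kernel $\psi$, the numbers $N(\psi)$ and $[D(U*\psi)(0)\xi]$ differ by at most $C\|\psi\|_*r^{-3\gamma}$.

b) Suppose that $N(\phi_0)\le C_\rho r^{-\eps}$. Then $N(\psi)\le C_\rho\|\psi\|_*r^{-\eps}$ for every kernel, and $N(\psi)\le r^{\kappa/4}$ for every negligible kernel.
\end{lem}

\begin{proof}
a) Let $\mathcal B$ be the convex hull of $S_{x,r}$. By Lemma \ref{basic} e), $|H\xi|\le C\omega$ on $\mathcal B$. By parts d) and a) of that lemma, the odd part of $U$ about any point of $\mathcal B$ is at most $C\omega$ in the unit ball. Normalize $\|\psi\|_*=1$. Since $D^2\psi$ is odd, $|D^2(U*\psi)|\le C\omega$ on $\mathcal B$. Also $|D^3(U*\psi)|\le C$, so the $C^\gamma$ seminorm of $D^2(U*\psi)$ on $\mathcal B$ is at most $C\omega^{1-\gamma}$.

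Subtract from $U*\psi$ its first order Taylor polynomial at $0$. As $\mathcal B$ is convex, the $2$-jets of the remainder satisfy Whitney's conditions on $\mathcal B$ with constant $C\omega^{1-\gamma}\le Cr^{1-2\gamma}$. Whitney's extension theorem \cite[Chapter VI]{St} gives a).

b) Use coordinates $\xi_i$ in the basis $e_i$. By a), $[H\xi]\le C_\rho r^{-\eps}$. Since also $\omega[\xi_i]\le Cr^{-3\gamma}$, we get
\begin{equation}\label{coord}
(\mu_i+\omega)[\xi_i]\le C_\rho r^{-\eps}\quad\mbox{for all }i.
\end{equation}
Write
$$U*\psi(\xi)-U*\psi(0)=\sum_i\xi_iG_i(\xi),\qquad G_i(\xi)=\int_0^1(\partial_iU*\psi)(\lambda\xi)\,d\lambda.$$
By Lemma \ref{basic} d), $\|G_i\|_{C^6(B_2)}\le C\|\psi\|_*(\mu_i+\omega)$. With \eqref{coord}, this gives the first bound.

If $\psi$ is negligible, then $|G_i|\le r^\kappa(\mu_i+\omega)$ on $W\cap B_2$. By interpolation,
$$\|G_i\|_{C^3(W\cap B_2)}\le Cr^{\kappa/2-5\eps}(\mu_i+\omega).$$
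We expand once more, in the directions orthogonal to $W$:
$$G_i(\xi)=G_i(\xi-\xi')+\sum_{j>n}\xi_jG_{ij}(\xi),\qquad\|G_{ij}\|_{C^3(B_2)}\le Cr^{-9\eps}(\mu_i+\omega).$$
For $j>n$ we have $\mu_j\ge r^{1/2}$, so \eqref{coord} gives $r^{1+\gamma}[\xi_j]\le C_\rho r^{1/2-\eps}$. Therefore
\[
N(\psi)\le C_\rho(r^{\kappa/2-6\eps}+r^{1/2-11\eps})\le r^{\kappa/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{ind}]
If $r$ is less than the minimal distance between points of $S$, then $S_{x,r}=\{0\}$ and $N=0$. So we may assume that the proposition holds at radius $\rho r$ at all points of $S$, and prove it at $(x,r)$.

\smallskip
\textit{Step 1: Whenever (1) and (3) hold at a pair $(x,r)$, we have $N(\phi_0)\le Cr^{-\eps}$ there.}

If $\mu\ge r^{1-\gamma}$, this follows from (3). Otherwise let $B=D(U*\phi_H)(0)$. By (1) and Lemma \ref{err} a), $[B\xi]\le Cr^{-3\gamma}$. On $\ker\Pi$, both $B$ and $H$ have norm at most $Cr^{1-\gamma}$, by Lemma \ref{basic} d). On the range of $\Pi$, the map $B$ has a bounded left inverse, by \eqref{rank}. Hence $[\Pi\xi]\le Cr^{-3\gamma}$, and then $[H\xi]\le Cr^{-3\gamma}$. We conclude by Lemma \ref{err} a).

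\smallskip
\textit{Step 2: We have}
\begin{equation}\label{crude}
N_{x,r}(\phi_0)\le C\rho^{-\sigma}\max_{x'}N_{x',\rho r}(\phi_0)+C_\rho r^{-3\gamma}.
\end{equation}

By Lemma \ref{basic} c) and Lemma \ref{sep}, there is $M$ with $|M|\le C\rho^{-\sigma}$ and $|H-MH_\rho|\le C_\rho\omega$. Lemma \ref{err} a) then gives $N(\phi_0)\le C\rho^{-\sigma}N(\phi_0^\rho)+C_\rho r^{-3\gamma}$. By Lemma \ref{basic} a), $|U*\phi_0^\rho|\le C\omega$ on $S_{x,r}$. Now \eqref{crude} follows from Lemma \ref{glue}.

By Step 1 and \eqref{crude}, Lemma \ref{err} b) applies at $(x,r)$ and at each $(x',\rho r)$.

We also obtain (3) when $r^{1-\gamma}\le\mu\le r^\theta$. Indeed, by \eqref{persist} and for $\rho$ small, (3) applies at each $(x',\rho r)$. Thus
$$N(\phi_0)\le C\rho^{\gamma-\sigma-\sigma\eps}\mu^{-\eps}r^\gamma+C_\rho r^{-3\gamma}\le\mu^{-\eps}r^\gamma,$$
because $\gamma>\sigma+\sigma\eps$ and $\mu^{-\eps}r^\gamma\ge r^{-4\gamma}$.

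\smallskip
\textit{Step 3: Let $\phi=\phi_H$ if $\mu\le r^\theta$, and $\phi=\phi_0$ otherwise. Then}
\begin{equation}\label{fine}
N_{x,r}(\phi^\rho)\le C\max_{x'}N_{x',\rho r}(\phi)+C_\rho r^{\eps-\gamma}.
\end{equation}

Apply Lemma \ref{main} with $s=\rho$ and $s'=r^\eps$. It gives $\phi^\rho=M\phi^{s'}+\psi$, with $|M|\le Cr^{-\eps\sigma}$ and $\psi$ negligible. At points of $S_{x,r}$ we have $|U*\phi^{s'}|\le C\omega(s')^{2-\sigma}$, by Lemma \ref{basic} a). Using Lemma \ref{err} b) for $\psi$,
$$\max_{S_{x,r}}|U*\phi^\rho-U*\phi^\rho(0)|\le Cr^{1-\sigma+2\eps(1-\sigma)}+r^{1+\gamma+\kappa/4}\le r^{1+\eps}.$$
Lemma \ref{glue} gives \eqref{fine}.

\smallskip
\textit{Step 4: The case $\mu>r^\theta$.}

By \eqref{persist}, $\mu(x',\rho r)>(\rho r)^\theta$, so $N_{x',\rho r}(\phi_0)\le(\rho r)^\gamma$. Use Lemma \ref{main} (2) with $s=1$ and $s'=\rho$. With Lemma \ref{err} b) and \eqref{fine}, it shows that both $N(\phi_0)$ and $N(\phi_H)$ are at most
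$$C\rho^{-\sigma}N(\phi_0^\rho)+r^{\kappa/4}\le C\rho^{\gamma-\sigma}r^\gamma+C_\rho r^{\eps-\gamma}+r^{\kappa/4}\le r^\gamma.$$
This proves (1) and (2). Since $\mu\le1$, it also proves (3).

\smallskip
\textit{Step 5: The case $\mu\le r^\theta$.}

Only (1) remains. Let $H'=H_{x',\rho r}$. By Lemma \ref{main} (1), both $H$ and $H'$ are within $C_\rho r^{\theta/(4d)}$ of $D^2q$. So $\|\phi_H-\phi_{H'}\|_*\le r^\kappa$. The induction hypothesis and Lemma \ref{err} b) at $(x',\rho r)$ give
$$N_{x',\rho r}(\phi_H)\le(\rho r)^\gamma+C_\rho r^{\kappa-\eps}.$$
The kernel $\phi_H-\phi_H^\rho$ is negligible, so by \eqref{fine}
\[
N(\phi_H)\le C\rho^\gamma r^\gamma+C_\rho(r^{\kappa-\eps}+r^{\eps-\gamma})+r^{\kappa/4}\le r^\gamma.\qedhere
\]
\end{proof}

\section{The good part and the top stratum}

In this section $1\le k\le d-1$ and $m=d-k$. At good points the contact set is thin at all scales, and the adapted kernels suffice. Their definition and \eqref{newton} are valid for $m=1$ as well.

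\begin{proof}[Proof of Theorem \ref{T1} a)]
Let $0\in\Sigma_g^k$, normalized by $DF(A_0)=I$, and let $\gamma$ be as in the statement. Choose $\alpha'<\alpha$, with $\alpha'<\frac12$ if $m=2$, and $\beta<1$, such that
$$\beta(1+\alpha')\ge1+\gamma.$$
Let $S$ be the intersection of $\Sigma^k_g$ with a small ball around $0$. By Theorem \ref{known} b), for $x,x'\in S$,
\begin{equation}\label{holder}
|A_x-A_{x'}|\le C|x-x'|^\beta,\qquad|A_x(x'-x)|\le C|x-x'|^{1+\beta}.
\end{equation}
For $x\in S$ write $\xi=t+y$, with $t\in W_x=\ker A_x$ and $y\perp W_x$. Put $V=u(x+\cdot)-p_x$, $\sa=DF(A_x)$, and $G_{x,r}=u*\phi_{A_x}^r$ for small dyadic $r$. Then
\begin{equation}\label{Gx}
G_{x,r}(x+\xi)=B_x\xi+V*\phi^r_{A_x}(\xi),\qquad|D^j(V*\phi^r_{A_x})|\le Cr^{1+\beta-j}\ \mbox{ in }B_{5r}.
\end{equation}
Here $B_x=\Pi\sa A_x$ vanishes on $W_x$ and is invertible on $W_x^\perp$.

\smallskip
\textit{Step 1: An expansion for $G_{x,r}$.}

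By Theorem \ref{known} b), c) and \eqref{sch}, almost everywhere in $B_{10r}$ we have
$$|D^2V|\le C\min\{1,r^{2+\beta}|y|^{-2}\}\ \mbox{ if }m\ge2,\qquad|D^2V|\le C\min\{1,r^{1+\beta}|y|^{-1}\}\ \mbox{ if }m=1.$$
Moreover $|\sa:D^2V|\le C|D^2V|^{1+\alpha'}$ almost everywhere. In the positivity set this follows from $F(A_x+D^2V)=F(A_x)$, and on the contact set from $D^2V=-A_x$. By the choice of $\alpha'$,
$$\int_{B_{10r}}|y|\,|\sa:D^2V|\le Cr^{d+1+\beta(1+\alpha')}\le Cr^{d+2+\gamma}.$$
By \eqref{newton}, $\phi_{A_x}^r-\phi_{A_x}^{r/2}=\sa:D^2\Gamma$ with $|D_t^j\Gamma|\le Cr^{-d-j}|y|$. So $g_r(t)=G_{x,r}(x+t)$ satisfies
$$|D^j(g_r-g_{r/2})|\le Cr^{2+\gamma-j}\qquad\mbox{for }|t|\le5r,\ j\le3.$$
Summing over larger scales gives $|D^3g_r|\le Cr^{\gamma-1}$ for $|t|\le5r$. Summing over smaller scales shows that the $2$-jet of $g_r$ at $0$ converges. By \eqref{Gx}, the limit is a homogeneous quadratic map $P_x:W_x\to W_x^\perp$, and it is bounded uniformly in $x$. Since $2\beta\ge1+\gamma$, \eqref{Gx} now gives
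\begin{equation}\label{exp}
G_{x,r}(x+t+y)=B_xy+P_x(t)+O(r^{2+\gamma})\qquad\mbox{for }|t|\le4r,\ |y|\le Cr^{1+\beta}.
\end{equation}

\smallskip
\textit{Step 2: Compatibility.}

Let $\mathcal M_x=\{x+t-B_x^{-1}P_x(t):t\in W_x\}$. Take $x,x'\in S$ with $r/2<|x-x'|\le r$, and a point $\bar x\in\mathcal M_{x'}\cap B_{3r}(x')$. By \eqref{exp} at $x'$, we have $|G_{x',r}(\bar x)|\le Cr^{2+\gamma}$.

By \eqref{holder}, $\bar x$ is within $Cr^{1+\beta}$ of $x+W_x$. So the odd part of $u$ about $\bar x$ is at most $Cr^{2+\beta}$ in $B_r$. Since $\|\phi_{A_x}-\phi_{A_{x'}}\|_*\le Cr^{\alpha\beta}$,
$$|G_{x,r}(\bar x)-G_{x',r}(\bar x)|\le Cr^{1+\beta+\alpha\beta}\le Cr^{2+\gamma}.$$
By \eqref{exp} at $x$, the point $\bar x$ is within $Cr^{2+\gamma}$ of $\mathcal M_x$.

Near $0$, each $\mathcal M_x$ is the graph over $W_0$ of a function $f_x$ with small gradient and uniformly bounded $C^3$ norm. We have shown that $|f_x-f_{x'}|\le Cr^{2+\gamma}$ in the ball of radius $r$ around the projection of $x'$. By \eqref{holder}, the projection of $S$ to $W_0$ is bi-Lipschitz. Hence the $2$-jets of the functions $f_x$ at the projected points satisfy Whitney's conditions for $C^{2,\gamma}$. The graph of a Whitney extension contains $S$.
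\end{proof}

Since $\Sigma^{d-1}=\Sigma^{d-1}_g$, this also completes the proof of Theorem \ref{T0}.

\begin{proof}[Proof of Theorem \ref{T1} b)]
We begin in the plane. Let $b=1+\alpha$ and $s=x_2^2/|x|^2$, so that
$$\partial_{22}|x|^{3+\alpha}=(3+\alpha)|x|^b(1+bs).$$
On the unit circle, the Hessian of $|x|^b(1+bs)$ has radial entry $b(b-1)(1+bs)>0$ and determinant $b^2(b-1)(3-(4-b^2)s^2)>0$. Hence for small $\lambda>0$, the Hessian of $(\lambda^2\partial_{11}+\partial_{22})|x|^{3+\alpha}$ is at least $c|x|^{\alpha-1}I$. Let
$$\psi=(\lambda^2x_1^2+x_2^2)^{\frac{3+\alpha}2}-\lambda^{3+\alpha}|x|^{3+\alpha}+\lambda^3x_2|x|^{2+\alpha}.$$
A change of variables in the first term shows that $D^2\triangle\psi\ge(c\lambda^2-C\lambda^3)|x|^{\alpha-1}I$. Fix $\lambda$ so that this coefficient is positive.

Since $\psi=0$ on $\{x_2=0\}$, we can write $\psi=x_2g$. Here $g$ is homogeneous of degree $2+\alpha$, smooth away from $0$, and $g(x_1,0)=\lambda^3|x_1|^{2+\alpha}$. Near $0$ define
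$$u=\tfrac12\big(1+\tfrac13x_2\big)\big(x_2-\tfrac12x_1^2-g\big)^2=\tfrac12x_2^2+\tfrac16x_2^3-\tfrac12x_1^2x_2-\psi+\mathcal E.$$
The remainder $\mathcal E$ is a finite sum of homogeneous functions of degree at least $4$, smooth away from $0$.

The map $X=(u_{11},u_{12})=-(x_2,x_1)+O(|x|^{1+\alpha})$ is a local $C^{1,\alpha}$ diffeomorphism, with $|D^2X|\le C|x|^{\alpha-1}$. Define $f$ by
$$f(X(x))=1-\triangle u(x)=\triangle\psi-\triangle\mathcal E.$$
Then $f\in C^{1,\alpha}$, $f(0)=0$ and $\nabla f(0)=0$. By the chain rule, $D^2f\ge c|X|^{\alpha-1}I$ for small $X\ne0$. So $f$ is convex and $f\ge c|X|^{1+\alpha}$ in some ball $\overline B_{r_1}$. For small $l>0$ set
$$\tilde f(X)=\min_{|X'|\le r_1}\big(f(X')+l|X-X'|\big),\qquad X\in\R^2.$$
This function is convex and $l$-Lipschitz, and it equals $f$ near $0$. Any minimizer satisfies $f(X')\le l|X'|$, so it lies in $B_{r_1/2}$. Hence the second differences of $\tilde f$ with small increment $h$ lie between $0$ and $C|h|^{1+\alpha}$, and $\tilde f\in C^{1,\alpha}(\R^2)$.

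The operator $F(M)=\mathrm{tr}\,M+\tilde f(M_{11},M_{12})$ satisfies our assumptions, and $F(D^2u)=1$ near $0$. The zero set of $u\ge0$ is the curve
$$x_2=\tfrac12x_1^2+\lambda^3|x_1|^{2+\alpha}+O(|x_1|^{3+\alpha}).$$
So $u$ is a solution. Since $u\in C^{3,\alpha}$, all points of the curve belong to $\Sigma^1_g$. The curve is not $C^{2,\gamma}$ for any $\gamma>\alpha$.

For general $d$ and $k$, regard $u$ as a function on $\R^d$, add $\frac12\sum_{i=3}^{d-k+1}x_i^2$ to it, and divide $F$ by $d-k$. The singular set becomes the product of the curve with $\R^{k-1}$.
\end{proof}

\end{document}
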